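\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\Fut}{\check{\mathrm{F}}\mathrm{ut}}
\newcommand{\cmu}{\bm{\check{\mu}}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\vol}{vol}
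\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\title[The $\mu$-CM line bundle]{The $\mu$-CM line bundle and its positivity on families of $\mu$K-polystable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Inoue attached to a torus equivariant polarized family over a smooth base a cohomology class, the derivative of the $\mu$-character, and proved that it is non-negative on test configurations of $\mu$-cscK manifolds. We strengthen both results.

On one hand, we realize the class as an $\bR$-line bundle over an arbitrary base and show that it descends to good moduli spaces of $\mu$K-semistable schemes.

On the other hand, we prove that this line bundle is big on every projective family of maximal variation whose general fibres are $\mu$-cscK manifolds, or uniformly $\mu$K-polystable normal varieties. The polarization, the automorphism groups and the degenerate fibres are arbitrary. Consequently, every proper good moduli space of such varieties is projective.
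\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The CM line bundle plays two roles in K-stability. On a test configuration its degree is the Donaldson--Futaki invariant, and on a moduli space it is the expected polarization.

Inoue \cite{Ino} developed its counterpart for $\mu$-cscK metrics, a class which contains cscK metrics and K\"ahler--Ricci solitons. His Theorem B assigns a cohomology class $\D_\xi\cmu^\lambda$ to an equivariant polarized family over a smooth base. His Theorem A says that this class has non-negative degree on every compactified test configuration of a $\mu$-cscK manifold. In \cite[section 3.2.3]{Ino} he raises three problems: to allow singular bases, to realize the class by a geometric object, and to descend it to moduli spaces.

We solve these problems for polarized families (Theorem B), and we extend the positivity from test configurations to arbitrary families (Theorem A). The main point is strict positivity. When $\xi$ acts non-trivially the automorphism groups of the fibres are infinite, so the argument must cope with automorphisms which need not act on the total space.

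\subsection{Backgrounds and key ingredients}

\subsubsection{Convention on families}

Schemes and stacks are of finite type over $\mathbb{C}$, and varieties are integral. We fix an algebraic torus $T$, a vector $\xi$ in its real Lie algebra $\mathfrak t$, and $\lambda\in\bR$. The parameter $\hbar$ of \cite{Ino} only rescales $\xi$, and we take $\hbar=1$.

A \textit{$T$-polarized family} $(\cX/B,\cL)$ over a connected algebraic stack $B$ consists of a flat projective morphism $\varpi:\cX\to B$ with fibres of pure dimension $n\ge1$, a fibrewise $T$-action, and a relatively ample $T$-linearized line bundle $\cL$. The $G$-equivariant families of \cite{Ino} are families over $[B/G]$. A family over a variety has \textit{maximal variation} if, over some dense open set, each isomorphism class of $T$-polarized fibres occurs only finitely many times.

Nothing below changes when $(\cL,\xi,\lambda)$ is replaced by $(\cL^r,\xi/r,\lambda/r)$. Thus $\bQ$-line bundles are allowed, and we may assume the following for all $k\ge1$: $\cL^k$ has no higher cohomology on the fibres, and the vector bundle $E_k=\varpi_*\cL^k$ is a quotient of $\Sym^kE_1$. We write $E_k=\bigoplus_mE_{k,m}$ for the weight decomposition and $\Pi\subset\mathfrak t^\vee$ for the convex hull of the weights of $E_1$.

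\subsubsection{The $\mu$-CM line bundle}

Put $v(x)=e^{-\langle x,\xi\rangle}$ on $\mathfrak t^\vee$, and let $f$ be a polynomial or a polynomial times $v$. We will establish expansions
\begin{equation}\label{expansion}
\begin{aligned}
\sum_mf(m/k)\rk E_{k,m}&=a_0(f)k^n+a_1(f)k^{n-1}+O(k^{n-2}),\\
\sum_mf(m/k)\det E_{k,m}&=\beta_0(f)k^{n+1}+\beta_1(f)k^n+O(k^{n-1}),
\end{aligned}
\end{equation}
the second one in a finite dimensional subspace of $\Pic(B)\otimes\bR$. We put
\[ w=\Big(4\pi\frac{a_1(v)}{a_0(v)}-\lambda\langle x,\xi\rangle+\lambda\frac{a_0(\langle x,\xi\rangle v)}{a_0(v)}\Big)v \]
and define the \textit{$\mu$-CM line bundle} by
\begin{equation}\label{Lambda}
\Lambda=\Lambda^\lambda_\xi(\cX/B,\cL):=\frac{\beta_0(w)-4\pi\beta_1(v)}{a_0(v)}\in\Pic(B)\otimes\bR.
\end{equation}
Since $a_0(w)=4\pi a_1(v)$, it is unchanged when $\cL$ is twisted by a line bundle from $B$.

\subsubsection{$\mu$K-stability}

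As we see in section \ref{construction}, the $\mu$-Futaki invariant $\Fut=\Fut^\lambda_\xi$ of an ample $T$-equivariant test configuration is the degree of $\Lambda$ on its compactification over $\bP^1$. A $T$-polarized scheme is \textit{$\mu$K-semistable} if $\Fut\ge0$ for all its $T$-equivariant test configurations.

Suppose that $T$ acts on $(X,L)$ through a torus $\bT$. A $\bT$-equivariant test configuration has a Duistermaat--Heckman measure $\mathrm{DH}(x,t)$, where $x$ is the $\bT$-weight and $t$ is the $\mathbb{G}_m$-weight. Its \textit{reduced norm} is
\[ \|\cX,\cL\|=\inf_{\ell\text{ affine}}\int|t-\ell(x)|\,\mathrm{DH}. \]

\begin{defin}
A normal $T$-polarized variety is \textit{uniformly $\mu$K-polystable} if there are such a torus $\bT$ and $\delta>0$ with $\Fut(\cX,\cL)\ge\delta\|\cX,\cL\|$ for all normal ample $\bT$-equivariant test configurations.
\end{defin}

Every polarized manifold with a $\mu^\lambda_\xi$-cscK metric has this property. Apostolov--Jubert--Lahdili \cite{AJL} prove the inequality for a maximal torus $\bT$ and smooth ample test configurations with reduced central fibre. They use the reduced $J$-norm, which dominates ours. The reduction in \cite[section 3.3.2]{Ino}, by base change, resolution and a small perturbation of the polarization, extends it to all normal ample test configurations. See \cite[Theorem B]{BJ} and \cite[Theorem C]{Tru} for the full Yau--Tian--Donaldson correspondence.

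\subsubsection{Key ingredient: approximation of filtrations}

A family over a curve induces a filtration on the section ring of each fibre. It need not be finitely generated, but its weights have a two-term expansion. We call such filtrations admissible. Their $\mu$-Futaki invariant and reduced norm are defined in section \ref{filtrations}.

\begin{thm}\label{approximation}
Let $\cF$ be an admissible $\bT$-invariant filtration on a normal polarized variety. There are normal ample $\bT$-equivariant test configurations $(\cX_q,\cL_q)$, $q=1,2,\dots$, with
\[ \lim_{q\to\infty}q^{-1}\|\cX_q,\cL_q\|=\|\cF\|,\qquad\limsup_{q\to\infty}q^{-1}\Fut(\cX_q,\cL_q)\le\Fut(\cF). \]
\end{thm}

This is related to the regularization of non-archimedean entropy. That problem was posed by Boucksom--Jonsson, reduced to a refined Fujita approximation by Li \cite{Li}, and solved by Trusiani \cite{Tru} with the help of multiplier ideals; see \cite{FHX} for klt varieties. We also use multiplier ideals. However, we must control the second coefficient of the actual weights of $\cF$, and we do not assume that $K_X$ is $\bQ$-Cartier. We therefore give an independent proof, based on a uniform Riemann--Roch inequality.

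\subsection{Main results}

\subsubsection{Positivity in families}

\begin{thmA}
Let $(\cX/B,\cL)$ be a $T$-polarized family over a projective variety.
\begin{enumerate}
\item If one fibre $\cX_b$ is a $\mu$K-semistable normal variety, then $\Lambda$ has non-negative degree on every irreducible curve through $b$, and $\Lambda$ is pseudoeffective.
\item Suppose that the family has maximal variation, and that the fibres over a Zariski dense set are uniformly $\mu$K-polystable normal varieties. Then $\Lambda$ is big.
\end{enumerate}
Both stability hypotheses hold for fibres which are $\mu^\lambda_\xi$-cscK manifolds.
\end{thmA}

The inequality in \cite[Theorem A]{Ino} is the conclusion of (1) for compactified test configurations.

\subsubsection{The line bundle on singular bases and on moduli spaces}

\begin{thmB}
Let $(\cX/B,\cL)$ be a $T$-polarized family over an algebraic stack.
\begin{enumerate}
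\item Construction: The expansions (\ref{expansion}) hold. The element $\Lambda^\lambda_\xi$ commutes with arbitrary base change, and it depends real analytically on $\xi$ within a finite dimensional subspace of $\Pic(B)\otimes\bR$.
\item Comparison: For a $G$-equivariant family over a smooth variety, the equivariant first Chern class of $\Lambda^\lambda_\xi$ is the class $\D_\xi\cmu^\lambda_{T\times G}$ of \cite[Theorem B]{Ino}.
\item Descent: Suppose that $B$ has affine diagonal and a good moduli space $\mathsf M$, and that the fibres over closed points of $B$ are $\mu$K-semistable. Then $\Lambda$ is the pullback of a unique $\Lambda_{\mathsf M}\in\Pic(\mathsf M)\otimes\bR$.
\item Ampleness: Suppose in addition that $\mathsf M$ is proper, that the fibres over closed points are uniformly $\mu$K-polystable normal varieties, and that each isomorphism class occurs at finitely many closed points. Then $\Lambda_{\mathsf M}$ is ample. In particular $\mathsf M$ is projective.
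\end{enumerate}
\end{thmB}

We do not construct moduli spaces: the existence and properness of $\mathsf M$ are hypotheses. Our proof of strict positivity also uses the uniform version of polystability in an essential way.

\subsubsection{Relation to earlier work}

For $\xi=0$, positivity on families whose fibres are all smooth and cscK comes from the Weil--Petersson metric \cite{FS,DN}. For anticanonically polarized Fano varieties it is due to Codogni--Patakfalvi \cite{CP} and, in the presence of automorphisms, to Xu--Zhuang \cite{XZ}. Hattori \cite{Hat2} treats specially K-stable varieties. The closest result is that of Apsley \cite{Aps}, who constructs a weighted CM class for Fano families, descends it as a numerical class and proves its ampleness. He also reports an unpublished proof by Inoue of nefness in the Fano case. Theorems A and B concern arbitrary polarizations, and the descent holds in the Picard group.

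We borrow several ideas. Harder--Narasimhan filtrations are used in this context in \cite{CP,XZ}, and filtrations with a two-term expansion in \cite{Hat1}. The specialization to torus invariant filtrations comes from \cite{CS}, the encoding of polynomial weights by fibre bundles from \cite{Don,HL}, and the ampleness lemma from \cite{Kol,KP}.

\section{Preliminaries on linear systems}\label{preliminaries}

Let $\bK$ be a function field of dimension $N=n+1\ge2$. A \textit{model} is a smooth projective variety with function field $\bK$. A \textit{divisor} is a divisor on some model, identified with its pullbacks. With this convention finitely many divisors have a maximum, and a finite dimensional subspace $W\subset\bK$ defines a free (that is, base point free) divisor $D(W)=\max_{f\in W}(-\operatorname{div}f)$.

If $M$ lives on $Y$, the number $K\cdot M^n:=K_Y\cdot M^n$ is independent of $Y$. If $M$ is free and \textit{birational}, meaning that it defines a birational morphism, then
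\begin{equation}\label{RR}
h^0(jM)=\frac{M^N}{N!}j^N-\frac{K\cdot M^n}{2\,n!}j^n+O(j^{n-1}).
\end{equation}
For big $D$ and nef and big $M$ we have the Khovanskii--Teissier inequality
\begin{equation}\label{KT}
\vol(D)\le(D\cdot M^n)^N/(M^N)^n.
\end{equation}

\subsection{A uniform Riemann--Roch inequality}

\begin{lem}\label{counting}
Let $H$ be very ample on a model and let $D$ be a divisor.
\begin{enumerate}
\item $h^0(D)\le\vol(D+NH)/N!$.
\item $h^0(jD+jNH)\ge j^Nh^0(D)$ for $j\ge1$.
\item If $D'$ is nef and $H^0(D'-D)\ne0$, then $h^0(D)-h^0(D-H)\le(D'+nH)^n\cdot H/n!$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $H^0(H)$ contains $1$ and local coordinates at a point. Let $\nu$ be the associated lexicographic $\bZ^N$-valued valuation. The set $S=\nu(H^0(D))$ has $h^0(D)$ elements, and $\nu(H^0(NH))\supset\{0,1\}^N$. Hence the Okounkov body of $D+NH$ contains $S+[0,1]^N$, which gives (1). The points $js+e$ with $s\in S$ and $e\in\{0,\dots,j-1\}^N$ are distinct, which gives (2). For (3), restrict to a general member of $|H|$ and apply (1) there to $D'$.
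\end{proof}

\begin{prop}\label{uniform RR}
Fix a model with canonical divisor $K_0$ and a very ample divisor $H_0$ on it. There is a constant $C$ with the following property. Let $M$ be free and birational, and put
\[ d=M^N,\qquad\rho=1+H_0\cdot M^n+\max\{0,\,d/N!-h^0(M)\}. \]
If $\rho\le d/C$, then $|K\cdot M^n|\le C\rho$, and for all $j\ge1$
\[ h^0(K_0+jM)\le\frac{j^Nd}{N!}+\frac{j^n}{n!}\Big(K_0\cdot M^n-\frac12K\cdot M^n\Big)+C\rho j^{n-1}. \]
\end{prop}

\begin{proof}
All constants in this proof are independent of $M$. Let $M$ live on a model $Y$ dominating the fixed one. Put $Q=K_Y-K_0\ge0$ and $e=Q\cdot M^n$, and note that $K_0\cdot M^n=O(\rho)$. By Kawamata--Viehweg vanishing, $p(j)=h^0(K_Y+jM)$ is a polynomial for $j\ge1$.

Cut $Y$ by general members of $|M|$ to get $Y=Z_0\supset\dots\supset Z_n$. The curve $Z_n$ maps birationally onto a non-degenerate curve of degree $d$ in $\bP^r$, where $r=h^0(M)-N$. For large $C$ we have $r-1\ge d/(2N!)$, so its genus is $O(d)$ by Castelnuovo's bound. By adjunction, $e=O(d)$.

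Choose a bounded integer $j_0>n+e/d$. Let $I_i(j)$ be the image of $H^0(K_Y+jM)$ in the sections over the scheme $Q\cap Z_i$. For $j\ge j_0$, restriction to $Z_n$ is surjective by vanishing, and restriction from $Z_n$ to $Q\cap Z_n$ is surjective because $(j-n)d>e$. Thus $\dim I_n(j)=e$. The equation of $Z_{i+1}$ is a non-zero divisor on $Q\cap Z_i$, so $\dim I_i(j)\ge\dim I_i(j-1)+\dim I_{i+1}(j)$. Hence $\dim I_0(j)\ge e\binom{j-j_0+n}{n}$ for $j\ge j_0$, and for all $j\ge1$ we get
\begin{equation}\label{drop}
h^0(K_0+jM)=p(j)-\dim I_0(j)\le p(j)-ej^n/n!+O(ej^{n-1}).
\end{equation}

Next we claim that, with constants $C_j$ depending on $j$,
\begin{equation}\label{two sided}
j^Nd/N!-C_j\rho\le h^0(K_0+jM)\le p(j)\le j^Nd/N!+C_j(e+\rho).
\end{equation}
The last inequality follows from Lemma \ref{counting} (1), (\ref{KT}) and $e+\rho=O(d)$. For the first one, Lemma \ref{counting} (2) gives $h^0(jM+jNH_0)\ge j^N(d/N!-\rho)$. We subtract $H_0$ repeatedly by Lemma \ref{counting} (3) until we reach $jM-cH_0$, where $c$ is fixed with $H^0(K_0+cH_0)\ne0$. Each step costs at most $C_j\rho$, since $M^{N-i}\cdot H_0^i\le\rho$ for $i\ge1$ by log-concavity and $\rho\le d$.

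The polynomial $p(j)-j^Nd/N!$ has degree at most $n$, and its coefficient of $j^n$ is $K\cdot M^n/(2\,n!)$. By (\ref{two sided}) for $j=1,\dots,N$, all its coefficients are $O(e+\rho)$. So (\ref{drop}) gives
\[ h^0(K_0+jM)\le\frac{j^Nd}{N!}+\frac{j^n}{2\,n!}(K_0\cdot M^n-e)+C'(e+\rho)j^{n-1}. \]
Comparing with the lower bound in (\ref{two sided}) for one fixed $j\ge4\,n!\,C'$, we find $e=O(\rho)$. Both claims follow.
\end{proof}

\subsection{Graded linear series}

Let $V_k\subset\bK$ be subspaces such that $1\in V_1$, $V_1$ generates $\bK$, $V_kV_l\subset V_{k+l}$, and $V_k\subset H^0(kD_0)$ for a fixed ample $D_0$. Put $M_k=D(V_k)$. Since $M_k+M_l\le M_{k+l}$, the limits
\[ \mathsf v=\lim M_k^N/k^N,\qquad\langle D\rangle=\lim D\cdot M_k^n/k^n \]
exist, and $M_k^N\le\mathsf vk^N$ and $\langle M_k\rangle\le\mathsf vk$. Fujita approximation \cite{LM} gives $\mathsf v=\lim N!\dim V_k/k^N$. By (\ref{KT}), every nef $A$ satisfies
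\begin{equation}\label{KT2}
A^N\le\langle A\rangle^N/\mathsf v^n.
\end{equation}
We assume that
\[ b:=\liminf_{k\to\infty}k^{-n}\big(\dim V_k-\mathsf vk^N/N!\big) \]
is finite.

\begin{lem}\label{twist}
For every divisor $D$ we have
\[ h^0(M_k+D)\ge\mathsf vk^N/N!+\big(b+\langle D\rangle/n!-o(1)\big)k^n. \]
\end{lem}

\begin{proof}
Write $D=D_1-D_2$ with $D_1,D_2$ very ample on a model. Fix $r$, a general $Z=\operatorname{div}s\in|D_1|$, and a section $s'$ of $D_1$ not vanishing on $Z$. Restricting $sV_k+s'V_k$ to $Z$ gives
\[ h^0(M_k+D_1)-\dim V_k\ge\dim(V_r|_Z)^{\lfloor k/r\rfloor}=\frac{D_1\cdot M_r^n}{r^n\,n!}k^n+O(k^{n-1}). \]
Letting $r\to\infty$ proves the claim for $D_1$. Now subtract $D_2$ by Lemma \ref{counting} (3).
\end{proof}

The second part of the next proposition says that an approximate $J$-th root of $M_{Jk}$ has the correct second coefficient up to $O(1/J)$.

\begin{prop}\label{roots}
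\begin{enumerate}
\item The numbers $\langle K_Y\rangle$, where $Y$ runs over all models, are bounded above.
\item For every $c_0>0$ there is $C$ with the following property. Let $J\ge1$, let $H$ be a free divisor, and let $\Psi\ge0$ be a $\bQ$-divisor with $J\Psi$ integral and $\langle\Psi\rangle\le c_0$. Suppose that for infinitely many $k$ we have free divisors $A_k$ with
\[ A_k\ge M_{Jk}/J+H+\Psi,\qquad\langle A_k\rangle\le\mathsf vk+\langle H+\Psi\rangle+J^{-2}. \]
Then $A_k^N/k^N\to\mathsf v$ and
\[ \liminf_k\frac{-K\cdot A_k^n}{2\,n!\,k^n}\ge b-\frac CJ. \]
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $M=M_k$ we have $\rho=O(k^n)$. So Proposition \ref{uniform RR} gives $K_Y\cdot M_k^n\le K\cdot M_k^n=O(k^n)$, uniformly in $Y$.

(2) By (\ref{KT2}),
\begin{equation}\label{volume of A}
A_k^N/N!\le\mathsf vk^N/N!+\big(\langle H+\Psi\rangle+J^{-2}+o(1)\big)k^n/n!.
\end{equation}
Since $A_k\ge M_k+H$, the divisor $A_k$ is birational and $A_k^N/k^N\to\mathsf v$. For nef $D$ we also get $D\cdot A_k^n\ge D\cdot M_k^n$. Conversely, (\ref{KT2}) bounds $(A_k+\tau kD)^N\ge A_k^N+N\tau k\,D\cdot A_k^n$ from above. Letting $k\to\infty$ and then $\tau\to0$, we obtain $D\cdot A_k^n/k^n\to\langle D\rangle$. By linearity this holds for all $D$.

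Lemma \ref{twist} for $D=H$ and (\ref{volume of A}) show that, for large $k$, the number $\rho$ of $A_k$ is at most $(\langle H_0\rangle+c_0+|b|+2)k^n$. This bound is independent of $J$ and $H$. We apply Lemma \ref{twist} to the left side of
\[ h^0(M_{Jk}+K_0+JH+J\Psi)\le h^0(K_0+JA_k), \]
and Proposition \ref{uniform RR} and (\ref{volume of A}) to the right side. The terms involving $\mathsf v$, $K_0$ and $H+\Psi$ cancel. After division by $(Jk)^n$ there remains
\[ b\le\frac1{J\,n!}-\frac{K\cdot A_k^n}{2\,n!\,k^n}+\frac{C}{J}+o(1).\qedhere \]
\end{proof}

\section{The $\mu$-CM line bundle and filtrations}

\subsection{Construction of the line bundle}\label{construction}

\subsubsection{Polynomial weights}

A \textit{positive tuple} $u=(u_1,\dots,u_p)$, $p\ge0$, consists of integral affine functions on $\mathfrak t^\vee$ which are positive on $\Pi$. We put $u_i(k,m)=ku_i(m/k)$. The linear parts of the $u_i$ define a $T$-torsor over $(\bP^1)^p$. For a $T$-scheme $X$, let $X^u$ be the associated bundle. Let $L^u$ be the line bundle induced by $L$, twisted by $\cO(u_1(0),\dots,u_p(0))$. With the appropriate sign of the torsor,
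\begin{equation}\label{fibration}
H^0(X^u,kL^u)=\bigoplus_mH^0(X,kL)_m\otimes H^0\big(\cO(u_1(k,m),\dots,u_p(k,m))\big).
\end{equation}
Positivity of $u$ makes $L^u$ ample.

We apply the Knudsen--Mumford expansion \cite{KM} to $\cX^u\to B$. It is functorial, so it holds over a stack. It shows that $\sum_m\prod_i(u_i(k,m)+1)\det E_{k,m}$ is a polynomial in $k$ of degree at most $n+p+1$ with coefficients in $\Pic(B)\otimes\bQ$. By induction on $p$, the same holds with $\prod_iu_i(k,m)$ as the weight. These products span the homogeneous polynomials of degree $p$ in $(k,m)$. The ranks are treated in the same way with Hilbert polynomials. This proves (\ref{expansion}) for polynomial $f$.

\subsubsection{Proof of Theorem B (1)}

Give $\bZ\oplus\Pic(B)$ the ring structure in which $\Pic(B)$ has square zero. For graded bundles, the Laurent polynomial $[E]=\sum_m(\rk E_m,\det E_m)z^m$ is additive and multiplicative. Let $m_1,\dots,m_r$ be the weights of $E_1$. The Koszul complex of $\varpi^*E_1\to\cL$ gives
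\[ \sum_{i=0}^r(-1)^i[\textstyle\bigwedge^iE_1][E_{k+r-i}]=0\qquad(k\ge1). \]
In terms of the shift $S$ in $k$, this reads $(\chi(S)+\chi'(S))[E_\bullet]=0$, where $\chi(S)=\prod_i(S-z^{m_i})$ and $\chi'(S)^2=0$. Multiplying by $\chi-\chi'$ gives $\chi(S)^2[E_\bullet]=0$. Hence all $\det E_{k,m}$ lie in the finitely generated group $\Gamma\subset\Pic(B)$ generated by those with $k\le2r$. Moreover
\[ \sum_mz^m\det E_{k,m}=\frac1{2\pi\sqrt{-1}}\oint\frac{S^{k-1}P(S,z)}{\chi(S)^2}\,dS \]
for a fixed $\Gamma$-valued $P$, polynomial in $S$ and Laurent polynomial in $z$. The contour encloses the roots of $\chi$.

Let $\xi$ range over a bounded open set of $\mathfrak t\otimes\mathbb C$. Substitute $z^m=e^{-\langle m,\xi\rangle/k}$ and $S=e^{\zeta/k}$, with $\zeta$ on a large fixed circle. The integral becomes $k^{2r-1}$ times a function holomorphic in $(\xi,1/k)$ near $1/k=0$. It therefore has a Laurent expansion in $k$ whose coefficients are entire in $\xi$.

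The Taylor coefficients in $\xi$ of this function are the sums for the polynomial weights $f_p=(-\langle x,\xi\rangle)^p/p!$. So no power above $k^{n+1}$ occurs, and $\beta_i(v)=\sum_p\beta_i(f_p)$. Differentiation in $\xi$ gives (\ref{expansion}) for polynomial multiples of $v$, and the ranks are treated likewise. Analyticity of $\Lambda$ follows since $a_0(v)>0$. Compatibility with base change is inherited from the $E_{k,m}$. \qed

\subsubsection{Proof of Theorem B (2)}

We use the notation of \cite{Ino}. Apply the equivariant Riemann--Roch theorem to $E_k$ as in \cite[section 2.3.2]{Ino}, and evaluate the component of type $\langle p,1\rangle$ at $\xi$. This gives
\[ \sum_mf_p(m)\,c_{G,1}(E_{k,m})=\frac{\D_\xi(\cL^{\cdot n+p+1})_B}{(n+p+1)!}k^{n+p+1}-\frac{\D_\xi(\kappa_{\cX/B}.\cL^{\cdot n+p})_B}{2\,(n+p)!}k^{n+p}+\cdots. \]
Summing over $p$, we see that $\D_\xi(e^\cL)_B$, $\D_\xi(\kappa_{\cX/B}.e^\cL)_B$ and $\D_\xi(\cL.e^\cL)_B$ are the first Chern classes of
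\[ \beta_0(v),\qquad-2\beta_1(v),\qquad\beta_0((n+1-\langle x,\xi\rangle)v). \]
Similarly, the corresponding intersections on a fibre are $a_0(v)$, $-2a_1(v)$ and $a_0((n-\langle x,\xi\rangle)v)$. Substituting these in the formula for $\D_\xi\cmu^\lambda$ in \cite[section 3.2.3]{Ino} yields (\ref{Lambda}). For a compactified test configuration, the same substitution in the definition of $\Fut$ gives $\Fut=\deg\Lambda$. \qed

\subsubsection{Proof of Theorem B (3)}

A cocharacter of the stabilizer of a closed point defines a weight homomorphism $\Gamma\to\bZ$. By (2) and \cite[Theorem B (2)]{Ino}, the weight of $\Lambda$ is, up to sign, $\Fut$ of the associated product configuration. It vanishes, by semistability applied to the cocharacter and its inverse. So $\Lambda\in\Gamma_0\otimes\bR$, where $\Gamma_0$ is the common kernel of these homomorphisms.

The stabilizers of closed points are reductive with a bounded number of components. They therefore act trivially on a fixed power of each element of $\Gamma_0$. Pullback identifies $\Pic(\mathsf M)$ with the group of line bundles having this property \cite[Theorem 10.3]{Alp}. \qed

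\subsection{Approximation of filtrations}

\subsubsection{Admissible filtrations}\label{filtrations}

Let $(X,L)$ be a normal polarized variety on which $T$ acts through $\bT$, and put $R_k=H^0(X,kL)$. We describe a decreasing $\bR$-filtration by $\wt(s)=\max\{t:s\in\cF^t\}$. We write $\Wt(U)$ for the sum of the jumping numbers of the induced filtration on a subspace $U$. Filtrations of $R$, or of a Veronese subring, are assumed to satisfy $\wt(ss')\ge\wt(s)+\wt(s')$ and $|\wt|\le Ck$ on $R_k\setminus0$. Such a filtration is \textit{admissible} if for every polynomial $f$ on $\mathfrak t^\vee$
\begin{equation}\label{admissible}
\sum_mf(m/k)\Wt(R_{k,m})=b_0(f)k^{n+1}+b_1(f)k^n+o(k^n).
\end{equation}
Here $m$ runs over the weights of $T$, not those of $\bT$.

The variety $X$ is equivariantly birational to the product of a quotient of $\bT$ and a variety with trivial action. So there is a $\bZ^n$-valued valuation $\nu$ with one-dimensional leaves for which the $\bT$-weight of an eigenvector $s\in R_k$ is linear in $(k,\nu(s))$. Let $\Delta$ be the Okounkov body and $x$ the resulting affine map from $\Delta$ to the space of weights.

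A $\bT$-invariant filtration has an upper semicontinuous concave transform $\gamma_\cF$ on $\Delta$, with $\wt(s)\le k\gamma_\cF(\nu(s)/k)$ and $b_0(f)=\int_\Delta\gamma_\cF f(x)$; see \cite{BC}. We put $\|\cF\|=\inf_\ell\int_\Delta|\gamma_\cF-\ell(x)|$.

\begin{lem}\label{C1}
Let $\cF$ be admissible and $\bT$-invariant, with $0\le\wt\le Ck$. Then (\ref{admissible}) holds for all $C^1$ functions $f$, and $|b_1(f)|\le(C'+|b_1(1)|)\|f\|_{C^1}$. The constant $C'$ depends on $\cF$ only through $C$.
\end{lem}

\begin{proof}
The set $\nu(\cF^{kt}R_k)$ consists of lattice points of $k\{\gamma_\cF\ge t\}$. Compare lattice sums with integrals over these convex sets, and integrate over $t\in[0,C]$. For $f\ge0$ we find that the left side of (\ref{admissible}) is at most $b_0(f)k^{n+1}+C''\|f\|_{C^1}k^n$. For general $f$ we apply this to $\sup|f|\pm f$. Together with (\ref{admissible}) for $f=1$, this bounds the normalized error terms uniformly as functionals on $C^1$. The claim follows by density of polynomials.
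\end{proof}

We define $\Fut(\cF)=(b_0(w)-4\pi b_1(v))/a_0(v)$. Both $\Fut(\cF)$ and $\|\cF\|$ are homogeneous under scaling and invariant under the shift $\wt\mapsto\wt+ck$. Finitely generated $\bZ$-filtrations correspond to ample test configurations, with $\Wt(R_{k,m})=\deg E_{k,m}$ on the compactification \cite{BHJ}. For these we recover the earlier invariants.

\subsubsection{Proof of Theorem \ref{approximation}}

After a shift we have $k\le\wt\le Ck$ with $C$ an integer. Fix $q\ge1$ and a finite set $\mathcal U$ of positive tuples containing the empty tuple.

\textit{Step 1: graded linear series.}
Take an eigenvector $s_0\in R_1$, of $T$-weight $m_0$. Identify $L$ with $\operatorname{div}s_0$ and $R_k$ with $R_k/s_0^k$. In $\bK=\mathbb C(X)(t)$ put
\[ V_k=\bigoplus_{i\ge0}\cF^{i/q}R_k\cdot t^{-i},\qquad M_k=D(V_k),\qquad F=\{t=0\}. \]
Then $k(L+F)\le M_k\le k(L+qCF)$.

For $u\in\mathcal U$, formula (\ref{fibration}) turns a $T$-stable subspace $W\subset R_d[t^{-1}]$ into a subspace $W^u\subset\bK(y_1,\dots,y_p)$. An invariant divisor $D$, together with a number $d$ called its \textit{level}, gives a divisor $D^u$. It is the divisor induced by $D$ on the associated bundle plus $d\sum_iu_i(m_0)\{y_i=\infty\}$. This operation is additive and preserves inequalities between divisors of equal level. It satisfies $D(W)^u=D(W^u)$ at level $d$, and it preserves relative canonical divisors at level $0$.

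We apply section \ref{preliminaries} to each series $V^u_\bullet$, with $n+p$ in place of $n$. Put $f=\prod_iu_i$ and $f'=\sum_i\prod_{j\ne i}u_j$. Since $0\le\dim V_{k,m}-q\Wt(R_{k,m})\le\dim R_{k,m}$, the number $b$ of $V^u_\bullet$ is finite and
\begin{equation}\label{b of V}
b\ge q\big(b_1(f)+b_0(f')\big).
\end{equation}
Choose $J$ so that the error term $C/J$ of Proposition \ref{roots} (2), for $c_0=\langle F^u\rangle$, is less than $1$ for all $u\in\mathcal U$.

\textit{Step 2: the singular locus is negligible.}
Let $Y\to X$ be an equivariant resolution with an effective exceptional divisor $\Sigma$ such that $-\Sigma$ is relatively ample. Put $\Theta_c=\max(\Sigma-cF,0)$, of level $0$. We claim that $\langle\Theta_c^u\rangle=O(1/c)$.

Put $P=M_r/r$ and $\tau=qC/c$. If $st^{-i}\in H^0(jP)$ and $s\in H^0(Y,j(L-\tau\Sigma))$, then
\[ \operatorname{div}(st^{-i})+jP\ge j\tau\Sigma-jqCF=j\tau(\Sigma-cF). \]
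So $st^{-i}$ is a section of $j(P-\tau\Theta_c)$. Since $X$ is normal, $\Sigma\cdot L^{n-1}=0$, and hence $\vol(L-\tau\Sigma)=L^n-O(\tau^2)$. As $0\le i\le jqC$, we get $\vol(P-\tau\Theta_c)\ge P^N-O(\tau^2)$, uniformly in $r$. Now (\ref{KT}) gives $\Theta_c\cdot P^n=O(\tau)$. The same argument on $X^u$ proves the claim for each $u$.

\textit{Step 3: extracting a root.}
Consider the models which are $\bT\times\mathbb G_m$-equivariant modifications of $Y\times\bP^1$, isomorphic to it outside $F$. They form a directed set. By Proposition \ref{roots} (1) we can choose one, $\cY$, such that $\langle K^u_{\cY'/\cY}\rangle\le1/(4J^2)$ for every higher one $\cY'$ and all $u\in\mathcal U$.

There are finitely many $\bQ$-divisors $\Psi$ on $\cY$ supported on $F$ with coefficients in $[0,1)\cap J^{-1}\bZ$. They satisfy $\Psi\le F$, and we give them level $0$. Fix a very ample $H_1$ on $\cY$. Then choose a very ample divisor of level $a$,
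\[ H=aL-h\Sigma+(\text{a divisor supported on }F),\qquad h>0, \]
such that $H+\Psi-K_\cY-NH_1$ is ample for all these $\Psi$. Choose $c$ with $h\langle\Theta_c^u\rangle\le1/(2J^2)$ for $u\in\mathcal U$. After adding a multiple of $F$, we may assume $H\ge aL-h(\Sigma-cF)$.

Let $M'$ be the pushforward of $M_{Jk}$ to $\cY$, and let $\mathfrak b$ be the base ideal of $V_{Jk}$ in $|M'|$. Its zero locus lies in $F$ and has codimension at least two in $\cY$. We restrict $k$ to an infinite set on which $\Psi=\lceil M'/J\rceil-M'/J$ is constant.

Put $\mathfrak j=\cJ(\mathfrak b^{1/J})$. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[section 9.4]{Laz}, the sheaf $\cO(\lceil M'/J\rceil+H)\otimes\mathfrak j$ is generated by its space of sections $W\subset R_{k+a}[t^{-1}]$. Let $\cY'$ be an equivariant log resolution of $\mathfrak b$ and $\mathfrak j$, isomorphic to $\cY$ outside $F$. Then
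\[ M_{Jk}/J+H+\Psi\le D(W)\le M_{Jk}/J+H+\Psi+2K_{\cY'/\cY}. \]
The first inequality is $\mathfrak b\subset\cJ(\mathfrak b)\subset\mathfrak j^J$, which holds by subadditivity. The second follows from the definition of $\mathfrak j$: the divisor of $\mathfrak b$ is exceptional, so the rounding error is at most $K_{\cY'/\cY}$.

Put $l=k+a$ and $A_k=D(W+R_l)=\max(D(W),lL)$. Since $lL-D(W)\le aL-H\le h(\Sigma-cF)$, we have $A_k\le D(W)+h\Theta_c$. Therefore the divisors $A_k^u$ satisfy the hypotheses of Proposition \ref{roots} (2) for all $u\in\mathcal U$.

\textit{Step 4: the test configurations.}
The divisor $A_k$ is free and invariant, and $lL\le A_k\le l(L+q(C+1)F)$ for large $k$. So the formula
\[ H^0(jA_k)=\bigoplus_{i\ge0}\cG^{i/q}R_{jl}\cdot t^{-i} \]
defines a $\bT$-invariant filtration $\cG$ with jumps in $q^{-1}\bZ\cap[0,(C+1)jl]$. Its $q$-th multiple has a finitely generated normal Rees algebra, and hence comes from a normal ample test configuration.

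Extend $\nu$ to $\bK$ by $\nu(st^{-i})=(\nu(s),i)$. The Okounkov bodies of $V_\bullet$ and $A_k/l$ are the regions between $0$ and the graphs of $q\gamma_\cF$ and $q\gamma_\cG$. The body of $M_k$ lies in $k$ times the former and, after a fixed translation, in the body of $A_k$. Since $M_k^N/k^N$ and $A_k^N/k^N$ both tend to $\mathsf v$, we get $\gamma_\cG\to\gamma_\cF$ in $L^1$ as $k\to\infty$.

By (\ref{RR}) and (\ref{fibration}),
\[ \frac{-K\cdot(A_k^u)^{n+p}}{2\,(n+p)!\,l^{n+p}}=q\big(b_1^\cG(f)+b_0^\cG(f')\big)+a_0(f). \]
So by Proposition \ref{roots} and (\ref{b of V}), for large $k$ we have $\|\gamma_\cG-\gamma_\cF\|_{L^1}\le1/q$ and
\[ b_1^\cG(f)\ge b_1(f)-(a_0(f)+2)/q\qquad(u\in\mathcal U). \]
Call this filtration $\cG_q$.

Finally let $q\to\infty$ and let $\mathcal U$ exhaust the positive tuples. The numbers $b_1^{\cG_q}(1)$ are bounded below by the last inequality, and above by the proof of Lemma \ref{C1}. So the functionals $b_1^{\cG_q}$ are uniformly bounded on $C^1$. Take an integral cube containing $\Pi$ in its interior. The Bernstein polynomials of $v$ on this cube converge to $v$ in $C^1$, and they are non-negative combinations of products $\prod_iu_i$. Hence $\liminf b_1^{\cG_q}(v)\ge b_1(v)$. The $L^1$-convergence gives $b_0^{\cG_q}(w)\to b_0(w)$ and $\|\cG_q\|\to\|\cF\|$. \qed

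\section{Positivity of the $\mu$-CM line bundle}

\subsection{Semipositivity}

Let $E$ be a vector bundle on a smooth projective pointed curve $(C,c)$. The Harder--Narasimhan filtration, indexed by slopes, induces a filtration on $E_c$ with $\Wt(E_c)=\deg E$. It is compatible with direct sums, duals and tensor products. Morphisms of bundles induce \textit{filtered} maps, that is, maps which do not decrease $\wt$.

\begin{proof}[Proof of Theorem A (1)]
For a map $(C,c)\to(B,b)$, the bundles $E_k|_C$ give a multiplicative $T$-invariant filtration $\cF$ on the section ring of $\cX_b$. Its weights are at least $-O(k)$, since $R$ is generated by $R_1$. For $0\ne s\in R_k$, the inclusion $sR_k\subset R_{2k}$ gives $\Wt(R_{2k})\ge\wt(s)\dim R_k-O(k^{n+1})$, so $\wt(s)\le O(k)$. By (\ref{expansion}), $\cF$ is admissible and $\Fut(\cF)=\Lambda\cdot C$. Theorem \ref{approximation} shows that this is non-negative.

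By \cite{BDPP}, pseudoeffectivity is tested on complete intersection curves of very ample divisors on smooth birational models of $B$. A multiple of such a class is represented by a smooth irreducible curve through a point over $b$.
\end{proof}

\subsection{Bigness}

We now prove Theorem A (2). If $\Lambda$ is not big, we take a limit of Harder--Narasimhan filtrations along curves of small $\Lambda$-degree. Stability shows that the limit is asymptotically a product filtration. Adjoint bundles show that it is exactly one, and this contradicts maximal variation.

\subsubsection{Preparation}

The geometric generic fibre is a normal variety. By the reduced fibre theorem \cite[Theorem 2.1$'$]{BLR}, after an alteration of $B$ there is a finite modification of $\cX$, trivial on the generic fibre, which is flat with reduced fibres. We take $B$ smooth and projective. The modification is then normal by Serre's criterion, so it is the normalization and carries the $T$-action.

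Normalization enlarges each $\det E_{k,m}$ by an effective divisor. These divisors have a fixed support, and their sum over $m$ is $O(k^n)$. So normalization keeps $\beta_0$ and decreases $\Lambda$ by an effective class. We may therefore assume that \textit{all fibres are reduced}.

The dual of $\Omega^n_{\cX/B}$ equals $\omega_{\cX/B}^{-1}$ on the smooth locus of $\varpi$. After blowing up $B$, its strict transform $\mathcal N$ is flat over $B$. We keep $B$ smooth, twist $\cL$ so that $E_1$ is globally generated, and fix an ample line bundle $H$ on $B$. Let $V_0$ be a representation of $T$ isomorphic to the fibres of $E_1$.

\begin{lem}[cf. \cite{Kol,KP}]\label{ampleness}
For some $j,q\ge1$ and $a=qj\rk E_j$ there is a non-zero morphism
\[ \Phi:\Sym^a\Hom_T(V_0,E_1)\to(\det E_j)^q\otimes H^{-1}. \]
Each $\Phi_b$ is equivariant for the $T$-equivariant automorphisms of $(\cX_b,\cL_b)$, which act trivially on $H_b$.
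\end{lem}

\begin{proof}
Choose $j$ so that the fibres are cut out by equations of degree $j$. For $g\in\Hom_T(V_0,E_{1,b})$, let $p(g)$ be the $(\rk E_j)$-th exterior power of $\Sym^jV_0\to E_{j,b}$. For invertible $g$, the point $[p(g)]$ in a fixed projective space $\bP$ is the Hilbert point of $\cX_b$. Let $Z\subset B\times\bP$ be the closure of the set of these $(b,[p(g)])$.

By maximal variation, $Z\to\bP$ is generically finite onto its image. So $\cO(q)\otimes H^{-1}$ has a non-zero section $\sigma$ on $Z$ for some $q$. The rational section $(b,g)\mapsto\sigma(b,p(g))$ of $(\det E_j)^q\otimes H^{-1}$ is locally bounded on the smooth total space of $\Hom_T(V_0,E_1)$, hence regular. It is homogeneous of degree $a$ in $g$, and so defines $\Phi$. Composing $g$ with an automorphism multiplies $p(g)$ by the determinant of that automorphism on $E_{j,b}$, which gives the equivariance.
\end{proof}

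Fix a resolution $\cY\to\cX$. For a general fibre $(X,L)$, with resolution $Y\subset\cY$, put
\begin{gather*}
\Xi_l=H^0(X,-K_X+lL)\quad(l\gg0),\\
\Omega=H^0(Y,K_Y+(n+1)L),\qquad\Omega'=H^0(Y,K_Y+(n+2)L),\\
\Omega''=\Omega\cdot\Omega'\subset H^0(Y,2K_Y+(2n+3)L).
\end{gather*}
There is a dense open set of $B$ over which $\cY\to B$ is smooth and resolves the fibres, $\mathcal N$ restricts to $\cO_X(-K_X)$, $\Phi_b\ne0$, and $\Omega,\Omega',\Omega''$ form vector bundles compatibly with base change. We fix $b$ in this set such that $X=\cX_b$ is uniformly $\mu$K-polystable, with torus $\bT$. The spaces above do not depend on the resolution, so $\bT$ acts on them.

Let $(C,c)\to(B,b)$ be a pointed curve. Then $\cX_C$ is normal, and $\cX_C\to C$ is smooth outside codimension two. Choose a resolution of $\cX_C$ which agrees with the pullback of $\cY$ near $c$. Its relative canonical bundle and the sheaf $\mathcal N$ define vector bundles on $C$ with fibres
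\begin{equation}\label{spaces}
R_k,\quad\Xi_l,\quad\Omega,\quad\Omega',\quad\Omega''
\end{equation}
at $c$, so these spaces acquire filtrations. The products
\begin{equation}\label{products}
\Omega\otimes\Xi_l\to R,\qquad\Omega'\otimes\Xi_l\to R,\qquad\Omega''\otimes\Xi_l^{\otimes2}\to R
\end{equation}
are filtered. Indeed they are defined on the smooth locus of $\cX_C\to C$ and extend by normality.

The Riemann--Roch theorem on $\cX_C$ gives
\begin{equation}\label{factor three}
\begin{aligned}
\Wt(R_l)&=b_0(1)l^{n+1}+b_1(1)l^n+O(l^{n-1}),\\
\Wt(\Xi_l)&=b_0(1)l^{n+1}+3b_1(1)l^n+O(l^{n-1}),
\end{aligned}
\end{equation}
because the second coefficients are $-\frac12$ and $-\frac32$ times $K_{\cX_C/C}\cdot\cL^n/n!$.

We use two standard facts \cite[Theorems 14.4 and 21.1]{HPS}. Let $f:\mathcal Z\to S$ be a projective surjective morphism of smooth varieties, $A$ a line bundle on $\mathcal Z$, and $D\ge0$ a $\bQ$-divisor.
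\begin{itemize}
\item[(E)] Suppose that $f$ is smooth over $o\in S$, that $D$ does not contain the connected fibre $\mathcal Z_o$, and that $A-D$ is semiample over a neighbourhood of $o$. Then sections of $(K_{\mathcal Z_o}+A)\otimes\cJ(D|_{\mathcal Z_o})$ extend to sections of $(K_{\mathcal Z/S}+A)\otimes\cJ(D)$ over a neighbourhood of $o$.
\item[(P)] Suppose that $S$ is a projective curve, $\tau\in\bQ$, and $A-D-\tau f^*o$ is semiample. Then all Harder--Narasimhan slopes of $f_*((K_{\mathcal Z/S}+A)\otimes\cJ(D))$ are at least $\tau$.
\end{itemize}
Here (E) is the Ohsawa--Takegoshi theorem and (P) is the positivity of direct images. The latter reduces to the usual case $\tau=0$ by a base change branched at general points which makes $\tau$ integral.

\subsubsection{The limit filtration}

Suppose that $\Lambda$ is not big. By \cite{BDPP}, as before, there are pointed curves $(C_i,c_i)\to(B,b)$ such that $[C_i]/(H\cdot C_i)$ converges to a class $\alpha$ with $\Lambda\cdot\alpha\le0$. Let $\cF_i$ be the associated filtrations of the spaces (\ref{spaces}), with weights divided by $H\cdot C_i$.

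On each space these weights are bounded independently of $i$. For $R_k$ and $\Xi_l$ this holds because they come from fixed bundles on $B$. For $\Omega,\Omega',\Omega''$ the weights are non-negative by (P) and bounded above by (\ref{products}).

A filtration of a Hermitian space is the same as a Hermitian operator, whose eigenvalues are the jumps. In the resulting topology, bounded sequences of filtrations have convergent subsequences. For a convergent sequence and $s_i\to s$ we have $\wt(s)\ge\limsup\wt_i(s_i)$, and $\wt_i(s_i)\to\wt(s)$ for a suitable choice of $s_i$. Hence filtered maps stay filtered in the limit, and $\Wt$ of a subspace is upper semicontinuous.

Consider all subsequential limits of $g_i\cF_i$ with $g_i\in\bT$, taken simultaneously on the countably many spaces (\ref{spaces}). They form a non-empty closed $\bT$-stable set. Taking successive limits along a basis of one parameter subgroups, we find in it a \textit{$\bT$-invariant} member $\cF$. We rename the sequence converging to it $\cF_i$. All $\bT$-equivariant maps which come from morphisms of bundles on the curves $C_i$ are filtered for $\cF$.

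We have $\Wt(R_{k,m})=\det E_{k,m}\cdot\alpha$. As in the proof of (1), $\cF$ is therefore an admissible filtration of $R$, and $\Fut(\cF)=\Lambda\cdot\alpha\le0$. The first Chern class of $\varpi_*(\mathcal N\otimes\cL^l)$ is polynomial in $l$, so (\ref{factor three}) also holds for $\cF$.

Theorem \ref{approximation} gives $\delta\|\cF\|\le\Fut(\cF)$. Thus $\Fut(\cF)=0$ and $\gamma_\cF=\ell(x)$ for an affine function $\ell$. For an eigenvector $s$ of $\bT$-weight $m$ which is a section of $jK+kL$, put $\ell(s)=k\ell(m/k)$. This defines the \textit{product filtration} $\cF_\ell$ on all the spaces (\ref{spaces}), and we write $\Wt_\ell$ for its total weight. We have $\wt\le\ell$ on eigenvectors of $R$.

Moreover $\Fut(\cF_\ell)=0$, since it is linear in $\ell$ and non-negative for all integral $\ell$. So $\cF$ and $\cF_\ell$ have the same $b_0$ and the same $b_1(v)$. As $v>0$ on $\Pi$ and $\wt\le\ell$, we obtain
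\begin{equation}\label{almost product}
0\le\Wt_\ell(R_k)-\Wt(R_k)=o(k^n).
\end{equation}

\subsubsection{The limit filtration on adjoint spaces}

\begin{lem}\label{upper}
We have $\wt\le\ell$ on eigenvectors of $\Omega$, $\Omega'$ and $\Omega''$.
\end{lem}

\begin{proof}
The relation (\ref{factor three}) also holds for $\cF_\ell$. For integral $\ell$ this is the Riemann--Roch theorem on a compactified product configuration, and the general case follows by linearity. So (\ref{almost product}) gives $\Wt(\Xi_l)-\Wt_\ell(\Xi_l)=o(l^n)$. Hence there are non-zero eigenvectors $s_l\in\Xi_l$ with $\wt(s_l)\ge\ell(s_l)-o(1)$. Multiply by $s_l$ or $s_l^2$ as in (\ref{products}), use $\wt\le\ell$ on $R$, and let $l\to\infty$.
\end{proof}

In the next two lemmas $k\in\{n+1,n+2\}$, and $\sigma$ is a non-zero element of $H^0(Y,K_Y+kL)$.

\begin{lem}\label{adjoint}
Let $0\ne s\in R_l$ and let $e>0$ be rational with $el<k$. If $|\sigma|^2|s|^{-2e}$ is locally integrable on $Y$, then $\wt(\sigma)\ge e\wt(s)$.
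\end{lem}

\begin{proof}
First consider the filtration given by one curve $(C,c)$, and let $\tau<\wt(s)$ be rational. A bundle whose slopes are all at least $2g(C)$ is globally generated. So for large divisible $j$, the element $s^j$ extends to a section of $E_{jl}|_C(-j\tau c)$. Let $D$ be $e/j$ times its divisor on the resolution of $\cX_C$. Then $k\cL-D-e\tau Y\sim_\bQ(k-el)\cL$ is semiample. By (E), $\sigma$ lies in the image of the fibre of the sheaf in (P). Hence $\wt(\sigma)\ge e\tau$.

The assertion is homogeneous and invariant under $\bT$, so it holds for each $\cF_i$. Now choose $s_i\to s$ with $\wt_i(s_i)\to\wt(s)$. Passing to a subsequence, we may assume that $\{s_i\}$ has irreducible Zariski closure in $R_l\setminus0$ and that every subsequence is dense in it. Let $S$ be a resolution of this closure. We may assume that lifts of the $s_i$ converge to a point $o\in S$.

Apply (E) to $Y\times S\to S$, with $D$ equal to $e$ times the universal divisor. Multiplier ideals commute with restriction to general fibres \cite[section 9.5]{Laz}. So we obtain $\sigma_i\to\sigma$ with $|\sigma_i|^2|s_i|^{-2e}$ locally integrable for large $i$. Thus $\wt(\sigma)\ge\limsup\wt_i(\sigma_i)\ge e\wt(s)$.
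\end{proof}

\begin{lem}\label{lower}
If $\sigma$ is an eigenvector, then $\wt(\sigma)\ge\ell(\sigma)$.
\end{lem}

\begin{proof}
Fix $t_0<t_1<t_2<\ell(\sigma)/k$ and an eigenbasis $(e_i)$ of $R_1$. The measure $|\sigma|^2(\sum|e_i|^2)^{-k}$ is finite. Transform it by the real one parameter group of automorphisms which multiplies each eigenvector $s$ by $e^{r\ell(s)/2}$. This gives
\[ \int|\sigma|^2\Big(\sum_ie^{r(\ell(e_i)-t_2)}|e_i|^2\Big)^{-k}=\mathrm{const}\cdot e^{-r(\ell(\sigma)-kt_2)}. \]
Summing over $r=0,1,2,\dots$, we see that $|\sigma|^2\psi^{-k}$ is integrable, where
\[ \psi=\inf_{r\ge0}\max_ie^{r(\ell(e_i)-t_2)}|e_i|^2=\max_\theta\prod_i|e_i|^{2\theta_i}. \]
The second equality is linear programming duality. There $\theta$ runs over the points of the standard simplex with $\sum\theta_i\ell(e_i)\ge t_2$. In particular this polytope is non-empty. It lies in a rational subpolytope of the simplex on which $\sum\theta_i\ell(e_i)\ge t_1$.

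Take $l$ large and divisible, and let $W\subset R_l$ be spanned by the monomials $s$ in the $e_i$ with $\ell(s)\ge t_1l$. Write $|W|^2$ for the sum of their squared norms. Then $\psi\le|W|^{2/l}$, so $|\sigma|^2|W|^{-2k/l}$ is integrable. Also $W\supset e_i^{l-1}R_1$ for some $i$.

By (\ref{almost product}), the subspace $U_j=W^j\cap\cF^{t_0jl}R_{jl}$ has codimension $o(j^n)$ in $W^j$. Let $Y'\to Y$ be a log resolution of $W$ and $\sigma$, and let $M$ be the free part of $W$. Fix $\epsilon>0$ and put $j'=\lceil\epsilon j\rceil$. For $y\in Y'$ choose $s_y\in W$ generating $M$ at $y$. The space $s_y^{j-j'}W^{j'}$ has dimension at least $\dim R_{j'}$. So it meets $U_j$ non-trivially for large $j$, uniformly in $y$. Non-zero sections of $j'M$ have multiplicity $O(j')$ at every point. Hence the base ideal $\mathfrak u$ of $U_j$ in $|jM|$ has multiplicity $O(\epsilon j)$ everywhere.

Fix a positive rational $k'<k$. On $Y'$, the density of $|\sigma|^2|W|^{-2k'/l}$ is locally in $L^p$ for some $p>1$. For small $\epsilon$, the multiplicity bound puts $|\mathfrak u|^{-2k'/(jl)}$ locally in $L^{p/(p-1)}$. By H\"older's inequality, $|\sigma|^2|U_j|^{-2k'/(jl)}$ is locally integrable. Since $k'/(jl)<1$, the same holds with a general $s\in U_j$ in place of $U_j$ \cite[section 9.2]{Laz}. Lemma \ref{adjoint} gives $\wt(\sigma)\ge k't_0$. Now let $k'\to k$ and $t_0\to\ell(\sigma)/k$.
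\end{proof}

\subsubsection{Proof of Theorem A (2)}

By Lemmas \ref{upper} and \ref{lower}, $\cF=\cF_\ell$ on $\Omega$ and $\Omega'$. Consider the equivariant map
\[ \phi:\Hom(\Omega,\Omega')\to\Hom({\textstyle\bigwedge^2}\Omega,\Omega''),\qquad\phi(g)(\sigma\wedge\sigma')=\sigma g(\sigma')-\sigma'g(\sigma). \]
An element of its kernel is multiplication by a rational section $s$ of $L$ with $s\Omega\subset\Omega'$. By vanishing and Castelnuovo--Mumford regularity, $\Omega$ generates the pushforward of $K_Y+(n+1)L$ to $X$. So $s$ is locally integral over $\cO_X$, and it is regular as $X$ is normal. Thus $\ker\phi=R_1$.

The same argument on the normal variety $\cX_{C_i}$ shows that the corresponding map of bundles on $C_i$ has kernel $E_1|_{C_i}$. In particular it has constant rank near $c_i$. The normalized degree of its image is then at most $\Wt_i(\operatorname{im}\phi)$. Passing to the limit, we get
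\[ \Wt(R_1)\ge\Wt(\Hom(\Omega,\Omega'))-\Wt(\operatorname{im}\phi). \]
By Lemma \ref{upper} for $\Omega''$, the right side is at least
\[ \Wt_\ell(\Hom(\Omega,\Omega'))-\Wt_\ell(\operatorname{im}\phi)=\Wt_\ell(R_1). \]
Since $\wt\le\ell$, we conclude that $\cF=\cF_\ell$ on $R_1$.

Finally consider the non-zero equivariant filtered map $\Phi_b$ of Lemma \ref{ampleness}. Take an eigenvector of its source with non-zero image. By equivariance, its weight for $\cF=\cF_\ell$ is $q\Wt_\ell(R_j)$. The target line has weight
\[ q\Wt(R_j)-H\cdot\alpha\le q\Wt_\ell(R_j)-1. \]
This contradicts that $\Phi_b$ is filtered. Hence $\Lambda$ is big. \qed

\subsection{Ampleness on moduli spaces}

\begin{proof}[Proof of Theorem B (4)]
Let $Z\subset\mathsf M$ be an integral closed subspace of positive dimension. We first construct a smooth projective variety $B'$ and a map $B'\to B$ such that $B'\to Z$ is surjective and generically finite, and general points of $B'$ go to closed points of $B$.

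The fibre of $B$ over the generic point of $Z$ has a unique closed point. Its reduced closure $\mathfrak Z\subset B$ has $Z$ as a stable good moduli space in the sense of \cite{ER}. By \cite[Theorem 2.11 and Appendix B]{ER}, there is a birational morphism $\mathfrak Z'\to\mathfrak Z$ such that $\mathfrak Z'$ is a gerbe with connected reductive stabilizers over a Deligne--Mumford stack, and the latter is proper and generically finite over $Z$.

Pull the gerbe back to a smooth projective alteration of that Deligne--Mumford stack. After a finite \'etale cover, pinning the adjoint group reduces it to a gerbe banded by the centre, and we may assume that the centre is split. The group $H^2(-,\mathbb G_m)$ of a smooth variety is torsion, so this gerbe is induced from one banded by a finite group. That gerbe is a proper Deligne--Mumford stack, and a smooth projective alteration of it is the required $B'$.

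The family over $B'$ has maximal variation, and its general fibres are uniformly $\mu$K-polystable. By Theorem A (2), the pullback of $\Lambda_{\mathsf M}$ to $B'$ is big. Taking curves for $Z$, we see that $\Lambda_{\mathsf M}$ is nef. For arbitrary $Z$ we then get $\Lambda_{\mathsf M}^{\dim Z}\cdot Z>0$. The Nakai--Moishezon criterion holds for $\bR$-line bundles on proper algebraic spaces \cite{FM}, so $\Lambda_{\mathsf M}$ is ample.
\end{proof}

\end{document}
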